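\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{corE}{Corollary E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\Sh}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\bX}{\partial X}
\newcommand{\cX}{\overline X}

\title{Equidistribution and Irreducibility in CAT(-1) spaces\\
without Ahlfors regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an equidistribution theorem for the boundary representation of every
non-elementary divergent group of isometries of a proper CAT(-1) space, and
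deduce that this representation is irreducible. Ahlfors regularity, mixing and
finiteness of the Bowen-Margulis-Sullivan measure are not needed. For
geometrically finite Kleinian groups, the unweighted averages of Bader-Muchnik
and Boyer converge on $L^2$ exactly when no cusp has rank larger than the
critical exponent. Finally, the representation associated with any ergodic
conformal density is either irreducible or contained in a multiple of the
regular representation.
\end{abstract}

AMS subject classifications: Primary 37A30, 22D10; Secondary 20F67, 30F40.

AMS keywords: boundary representations, divergent groups, Harish-Chandra
function, cusps.

\section{Introduction}

Bader and Muchnik \cite{BM} showed that the fundamental group of a closed
negatively curved manifold acts irreducibly on the $L^2$ space of its
Patterson-Sullivan measure. They derived this from an ergodic theorem:
suitably normalized averages of the representation converge to operators of
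rank one. They also conjectured irreducibility for all boundaries of random
walks. This fails for certain solvable groups \cite{BHO}, but many positive
results are known in negative curvature.

The work closest to ours is that of Boyer \cite{Boy}, who proved the ergodic
theorem for discrete groups of isometries of CAT(-1) spaces under three
hypotheses. The length spectrum is non-arithmetic, the Patterson-Sullivan
measure is Ahlfors regular, and the Bowen-Margulis-Sullivan (BMS) measure is
finite. The last hypothesis enters through Roblin's equidistribution theorem.
Related results cover lattices in semisimple groups \cite{CS,BLP}, hyperbolic
groups \cite{Ga}, unimodular locally compact hyperbolic groups \cite{Gl},
Gibbs measures of convex cocompact groups \cite{BoM} and mapping class groups
\cite{Ma}.

Ahlfors regularity is very restrictive when there are parabolic elements. A
geometrically finite Kleinian group satisfies it only if the rank of every
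cusp equals the critical exponent. Boyer suggests that his method should reach
further geometrically finite groups, given two-sided estimates for the
Harish-Chandra function. We show that such estimates can be avoided, and that
divergence of the Poincar\'e series can replace all three hypotheses.

\subsection*{Main Results}

Let $\Gamma$ be a non-elementary discrete group of isometries of a proper
CAT(-1) space $(X,d)$, and let $\cX=X\cup\bX$. Let $(\mu_y)_{y\in X}$ be a
$\Gamma$-invariant conformal density of dimension $\alpha>0$. Thus the $\mu_y$
are finite non-zero measures on $\bX$ such that
\[
\gamma_*\mu_y=\mu_{\gamma y},\qquad
\frac{d\mu_z}{d\mu_y}(v)=e^{\alpha\beta_v(y,z)},\qquad\text{where }
\beta_v(y,z)=\lim_{a\to v}\big(d(y,a)-d(z,a)\big).
\]
Fix any $x\in X$ and normalize $\mu:=\mu_x$ to have mass one. Write
$|y|=d(x,y)$, $|\gamma|=|\gamma x|$ and $L^p=L^p(\bX,\mu)$. The boundary
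representation on $L^2$ and its Harish-Chandra function are
\[
\pi(\gamma)\xi(v)=e^{\frac\alpha2\beta_v(x,\gamma x)}\xi(\gamma^{-1}v),
\qquad \phi(\gamma)=\langle\pi(\gamma)\one,\one\rangle .
\]
We call $\Gamma$ \emph{divergent} if $\sum_\gamma e^{-\alpha|\gamma|}=\infty$.
Then $\alpha$ is the critical exponent and $\mu$ is the Patterson-Sullivan
measure. Groups with finite BMS measure are divergent.

A \emph{weight} is a finitely supported probability measure $\theta$ on
$\Gamma$ with $\theta(\gamma^{-1})=\theta(\gamma)$. For $f\in C(\cX)$ put
\[
\M_\theta(f)=\sum_\gamma\theta(\gamma)f(\gamma x)\frac{\pi(\gamma)}{\phi(\gamma)},
\qquad \M(f)\xi=\Big(\int\xi\,d\mu\Big)f_{|\bX}.
\]
These are \emph{operator-valued measures}, that is, elements of
$\mathcal L(C(\cX),\mathcal B(L^2))
=(C(\cX)\widehat\otimes L^2\widehat\otimes\overline{L^2})^*$.
A sequence $\M_{\theta_n}$ converges weak* to $\M$ if and only if
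\begin{equation}\label{conv}
\langle\M_{\theta_n}(f)\xi,\eta\rangle\longrightarrow
\int\xi\,d\mu\int f\overline\eta\,d\mu\qquad\text{for all }f\in C(\cX)
\end{equation}
holds for all $\xi,\eta\in L^2$. We use two explicit sequences. The
\emph{ball weights} are
\[
\theta_n(\gamma)=Z_n^{-1}e^{-\alpha|\gamma|}\one_{\{|\gamma|\le n\}},\qquad
Z_n=\sum_{|\gamma|\le n}e^{-\alpha|\gamma|}.
\]
The \emph{annular weights}, used in \cite{Boy}, are the uniform measures on
$C_n=\{\gamma: n-\rho\le|\gamma|<n+\rho\}$, where $\rho>0$.

\begin{thmA}[Equidistribution]
Assume that $\Gamma$ is divergent, and let $1<p,q\le\infty$ satisfy
$1/p+1/q<1$.
\begin{enumerate}
\item There are weights $\theta_n$ such that $\M_{\theta_n}$ converges weak*
to $\M$ and $\|\M_{\theta_n}\|\to1$.
\item The ball weights satisfy \eqref{conv} for all $\xi\in L^p$ and
$\eta\in L^q$.
\item If the BMS measure is finite and the spectrum is non-arithmetic, then
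for every $\rho>0$ the annular weights satisfy \eqref{conv} for all
$\xi\in L^p$ and $\eta\in L^q$. If moreover $\mu$ is Ahlfors $\alpha$-regular
on the limit set, the convergence is weak*.
\end{enumerate}
\end{thmA}

The last assertion is \cite[Theorem A]{Boy}, here for every $\rho$. The
weights in (1) come from a separation argument and are not explicit.

\begin{corB}[Ergodicity and irreducibility]
If $\Gamma$ is divergent, then the projection onto the constants is the weak
limit of a sequence of convex combinations of the operators
$\pi(\gamma)/\phi(\gamma)$, and $\pi$ is irreducible.
\end{corB}

One would like to take $p=q=2$ in (3) without assuming regularity. This is
impossible, and for Kleinian groups we find the exact obstruction.

\begin{thmC}[The endpoint]
Let $\Gamma$ be a non-elementary geometrically finite group of isometries of
a real hyperbolic space, with critical exponent $\alpha$. Let $\theta_n$ be
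the annular weights, for any $x$ and any $\rho>0$.
\begin{enumerate}
\item If every cusp has rank at most $\alpha$, then $\M_{\theta_n}$ converges
weak* to $\M$.
\item Otherwise $\|\M_{\theta_n}(\one)\|\ge cn$ for some $c>0$ and all large
$n$. Hence the sequence $\langle\M_{\theta_n}(\one)\xi,\eta\rangle$ is
unbounded for some $\xi,\eta\in L^2$.
\end{enumerate}
\end{thmC}

The second case includes every non-elementary finitely generated Fuchsian
group of infinite covolume with a cusp, since then $\alpha<1$. Our last
theorem does not assume divergence.

\begin{thmD}[Dichotomy]
Let $(\mu_y)$ be any $\Gamma$-invariant conformal density such that $\Gamma$
acts ergodically on $(\bX,\mu)$. Then exactly one of the following holds:
$\pi$ is irreducible, or $\pi$ is contained in a multiple of the regular
representation of $\Gamma$.
\end{thmD}

Ergodicity is clearly necessary for irreducibility. The following examples are
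all ergodic, and are divergent only for $k=2$. So both alternatives occur when
the Poincar\'e series converges.

\begin{corE}
Let $X$ be the Cayley tree of the free group $\mathbb F_k$, $k\ge2$, with the
uniform measure on $\bX$. The restriction of the boundary representation to
$[\mathbb F_k,\mathbb F_k]$ is irreducible if and only if $k\le6$.
\end{corE}

As in \cite{BM,Boy}, the proof of Theorem A has two steps.

\textbf{Step 1:} uniform bounds. We dominate the normalized square root of the
Poisson kernel by a maximal function. This needs no estimate for $\phi$.

\textbf{Step 2:} identification of the limit. It suffices that
$e^{\alpha|\gamma|/2}\phi(\gamma)$ tend to infinity in probability, at any
rate.

\subsection*{Structure of the paper}
Section \ref{prelim} contains the background and the maximal inequality.
Sections \ref{bounded} and \ref{coeff} carry out the two steps, and Section
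\ref{conclusion} deduces Theorem A and Corollary B. Theorem C is proved in
Section \ref{cusps}. Theorem D and Corollary E are proved in Section
\ref{dichotomy}.

\section{Preliminaries}\label{prelim}

Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on the data fixed
in the discussion, but not on $n$, $\gamma$ or variable points. We write $D_y$
for the Dirac mass at $y$, and $\Lambda$ for the limit set.

\subsection{CAT(-1) spaces and shadows}
We refer to \cite{Bou} and \cite[Chapitre 1]{Ro}. The Gromov product
$(a|b)=\frac12(|a|+|b|-d(a,b))$ extends continuously to
$\cX\times\cX\to[0,\infty]$. There is $\delta\geq0$ such that, for
$a,b,c\in\cX$,
\begin{equation}\label{hyp}
(a|c)\ge\min\{(a|b),(b|c)\}-\delta .
\end{equation}
For $y\in X$, $v\in\bX$, $a\in\cX$ and $\gamma\in\Gamma$ we have
\begin{equation}\label{ident}
(a|y)\le|y|,\qquad \beta_v(x,y)=2(v|y)-|y|,\qquad
(\gamma a|\gamma x)+(a|\gamma^{-1}x)=|\gamma|.
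\end{equation}
The function $e^{-(v|w)}$ is a metric on $\bX$, with open balls $B(w,r)$. We
define shadows by
\[
\Sh_R(y)=\{v\in\bX:(v|y)\ge|y|-R\}=\{v\in\bX:\beta_v(x,y)\ge|y|-2R\}.
\]
Conformality gives
\begin{equation}\label{upper}
\mu(\Sh_R(y))\le e^{2\alpha R}e^{-\alpha|y|}\|\mu_y\|.
\end{equation}
By Sullivan's shadow lemma \cite[Lemme 1.3]{Ro} we may fix $R_0$ such that
$\Sh_\gamma:=\Sh_{R_0}(\gamma x)$ satisfies
$\mu(\Sh_\gamma)\asymp e^{-\alpha|\gamma|}$. From \eqref{hyp} we get
\begin{align}
\big|(v|y)-\min\{(v|w),|y|\}\big|&\le R+\delta
&&\text{if }w\in\Sh_R(y),\ v\in\bX,\label{compare}\\
d(y,y')&\le\big||y'|-|y|\big|+2R+2\delta
&&\text{if }\Sh_R(y)\cap\Sh_R(y')\ne\varnothing.\label{aligned}
\end{align}
By \eqref{aligned}, the shadows $\Sh_\gamma$ with $|\gamma|$ in an interval of
given length have bounded multiplicity. In particular $Z_{n+c}-Z_n=O(1)$ for
each fixed $c$.

\subsection{Two theorems from Roblin's memoir}
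A point $w\in\bX$ is \emph{conical} if, for some $R$, it lies in
$\Sh_R(\gamma x)$ for infinitely many $\gamma$.

\begin{theorem}[{\cite[Th\'eor\`eme 1.7, Corollaire 1.8]{Ro}}]\label{HTS}
If $\Gamma$ is divergent, then $\mu$-almost every point is conical, and the
$\Gamma$-invariant conformal density of dimension $\alpha$ is unique up to a
scalar.
\end{theorem}

\begin{theorem}[{\cite[Th\'eor\`eme 4.1.1]{Ro}}]\label{roblin}
If the spectrum is non-arithmetic and the BMS measure $m_\Gamma$ is finite,
then
$\alpha\|m_\Gamma\|e^{-\alpha t}\sum_{|\gamma|<t}
D_{\gamma x}\otimes D_{\gamma^{-1}x}$
converges weak* to $\mu\otimes\mu$ on $\cX\times\cX$ as $t\to\infty$.
\end{theorem}

\subsection{The Harish-Chandra function and a maximal inequality}
For $y\in X$ put
\[
b_y(v)=e^{\frac\alpha2\beta_v(x,y)},\qquad
H(y)=\int e^{\alpha(v|y)}d\mu(v),\qquad
k_y(v)=\frac{e^{\alpha(v|y)}}{H(y)}.
\]
Then $\pi(\gamma)b_y=b_{\gamma y}$, $\|b_y\|_2^2=\|\mu_y\|$ and
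$b_y=e^{-\alpha|y|/2}H(y)k_y$. In particular
\[
\phi(\gamma)=e^{-\alpha|\gamma|/2}H(\gamma x),\qquad
H(\gamma x)=H(\gamma^{-1}x),\qquad
k_{\gamma x}=\pi(\gamma)\one/\phi(\gamma).
\]
Since $\beta_v(x,y)\le(v|y)$, we have $H(y)\ge\max\{1,\|\mu_y\|\}$.

For a finite positive measure $\tau$ on $\bX$, $w\in\bX$ and
$0\le s\le\infty$, set
\begin{equation}\label{layer}
I_s^\tau(w)=\int e^{\alpha\min\{(v|w),s\}}d\tau(v)
=\alpha\int_{e^{-s}}^\infty\tau(B(w,r))\,r^{-\alpha-1}dr ,
\end{equation}
and write $I_s=I^\mu_s$. By \eqref{compare}, for $w\in\Sh_R(y)$ and with
constants depending on $R$,
\begin{equation}\label{HI}
H(y)\asymp I_{|y|}(w),\qquad
\int k_y\,d\tau\asymp I^\tau_{|y|}(w)/I_{|y|}(w).
\end{equation}

\begin{lemma}\label{conical}
If $w$ is conical, then $I_\infty(w)=\infty$.
\end{lemma}
\begin{proof}
Let $w\in\Sh_R(\gamma_ix)$ with $|\gamma_i|\to\infty$. On $\Sh_{\gamma_i}$ we
have $(v|w)\ge|\gamma_i|-O(1)$, so
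$\int_{\Sh_{\gamma_i}}e^{\alpha(v|w)}d\mu(v)\gtrsim1$. As
$\mu(\Sh_{\gamma_i})\to0$, the integrand is not in $L^1$.
\end{proof}

Since $\mu$ need not be doubling, we use a maximal function with enlarged
balls, as in \cite{NTV}:
\[
\tau^*(w)=\sup_{r>0}\frac{\tau(B(w,r))}{\mu(B(w,5r))}\qquad
(w\in\operatorname{supp}\mu).
\]
For $g\in L^1$ let $g^*=(|g|\mu)^*$. The $5r$-covering lemma gives
$\mu\{\tau^*>\lambda\}\le\|\tau\|/\lambda$. By Marcinkiewicz interpolation,
$g\mapsto g^*$ is bounded on $L^p$ for $p>1$. The second part of the next
lemma is a Fatou theorem for the square root of the Poisson kernel. See
\cite{Sj,Boy2} for earlier results of this kind.

\begin{lemma}\label{max}
\begin{enumerate}
\item For $w\in\operatorname{supp}\mu$ and $s<\infty$ we have
$I^\tau_s(w)\le5^\alpha\tau^*(w)I_s(w)$. Hence
$\int k_{\gamma x}\,d\tau\lesssim\tau^*(w)$ for almost every $w\in\Sh_\gamma$.
\item Let $h\in L^1$. For almost every $w$ with $I_\infty(w)=\infty$,
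\[
J_sh(w):=\frac1{I_s(w)}\int|h(v)-h(w)|\,e^{\alpha\min\{(v|w),s\}}d\mu(v)
\longrightarrow0\quad\text{as }s\to\infty.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), insert $\tau(B(w,r))\le\tau^*(w)\mu(B(w,5r))$ in \eqref{layer},
substitute $r'=5r$, and use \eqref{HI}.

Part (2) holds for continuous $h$, because the integral outside a fixed ball
about $w$ stays bounded while $I_s(w)\to\infty$. For general $h$ and
continuous $h_0$, part (1) therefore gives
$\limsup_sJ_sh\le5^\alpha(h-h_0)^*+|h-h_0|$ almost everywhere on
$\{I_\infty=\infty\}$. Let $h_0\to h$ in $L^1$ and use the weak type
inequality.
\end{proof}

\section{Uniform boundedness}\label{bounded}

In Sections \ref{bounded}--\ref{conclusion} the group $\Gamma$ is divergent.
To a weight $\theta$ we attach
\[
\sigma_\theta=\sum_\gamma\theta(\gamma)D_{\gamma x}\otimes D_{\gamma^{-1}x},
\qquad
S_\theta=\sum_\gamma\theta(\gamma)e^{\alpha|\gamma|}\one_{\Sh_\gamma},\qquad
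F_\theta=\sum_\gamma\theta(\gamma)k_{\gamma x}.
\]
Let $G\ge0$ be measurable. If $0\le a(\gamma)\le G$ almost everywhere on
$\Sh_\gamma$ for each $\gamma\in\operatorname{supp}\theta$, the shadow lemma
gives
\begin{equation}\label{transfer}
\sum_\gamma\theta(\gamma)a(\gamma)\lesssim\int G\,S_\theta\,d\mu .
\end{equation}

\subsection{Admissible weights}
\begin{defi}
A sequence of weights $\theta_n$ is \emph{admissible} if $\sigma_{\theta_n}$
converges weak* to $\mu\otimes\mu$ and $S_{\theta_n}$ is bounded in $L^r$ for
every $r<\infty$.
\end{defi}

\begin{prop}\label{admissible}
The ball weights are admissible. Under the hypotheses of Theorem
\ref{roblin} so are the annular weights, and for these
$|C_n|\asymp e^{\alpha n}$ and $\|S_{\theta_n}\|_\infty\lesssim1$ for large
$n$.
\end{prop}
\begin{proof}
For the annular weights, subtract the statements of Theorem \ref{roblin} at
$t=n\pm\rho$ and use the bounded multiplicity of shadows.

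For the ball weights we first compute moments, as in the classical proof that
divergence implies recurrence. Let $j\geq1$ be an integer and let
$c=2R_0+2\delta$. Suppose that $|\gamma_1|\le\dots\le|\gamma_j|\le n$ and
$\bigcap_i\Sh_{\gamma_i}\ne\varnothing$. Put $\gamma_0=e$ and
$g_i=\gamma_{i-1}^{-1}\gamma_i$. By \eqref{aligned},
$|g_i|\le|\gamma_i|-|\gamma_{i-1}|+c$. Therefore
\[
\mu\Big(\bigcap_i\Sh_{\gamma_i}\Big)\lesssim e^{-\alpha|\gamma_j|}
\le e^{\alpha jc}\prod_ie^{-\alpha|g_i|}.
\]
The $g_i$ determine the $\gamma_i$, so
$\int S_{\theta_n}^jd\mu\lesssim j!\,e^{\alpha jc}(Z_{n+c}/Z_n)^j$. This is
bounded in $n$.

Now let $\sigma$ be an accumulation point of $\sigma_{\theta_n}$. It is
carried by $\bX\times\bX$, since $Z_n\to\infty$. For $a\in\Gamma$ and
$f,f'\in C(\cX)$ with $f'\ge0$, we have
\[
\sum_{|\gamma|\le n}e^{-\alpha|\gamma|}f(a\gamma x)f'(\gamma^{-1}x)
=\sum_{|a^{-1}\gamma|\le n}e^{-\alpha|\gamma|}
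e^{\alpha(d(x,\gamma x)-d(ax,\gamma x))}f(\gamma x)f'(\gamma^{-1}ax).
\]
Replacing the range on the right by $|\gamma|\le n$ changes the sum by $O(1)$.
Moreover $f'(\gamma^{-1}ax)-f'(\gamma^{-1}x)\to0$ as $|\gamma|\to\infty$.
Dividing by $Z_n$ and passing to the limit, we obtain
\[
\int f(av)f'(w)\,d\sigma(v,w)
=\int e^{\alpha\beta_v(x,ax)}f(v)f'(w)\,d\sigma(v,w).
\]
So the first marginal of $f'(w)\,d\sigma(v,w)$, if non-zero, defines an
invariant conformal density of dimension $\alpha$. By Theorem \ref{HTS} it is
a multiple of $\mu$. Hence $\sigma=\mu\otimes\sigma'$, where $\sigma'$ is the
second marginal of $\sigma$. Since $\sigma$ is symmetric, $\sigma'=\mu$.
\end{proof}

\subsection{Bounds for the operator-valued measures}
\begin{prop}\label{bounds}
For every weight, $1\le\|\M_\theta\|\le\|F_\theta\|_\infty$. If $(\theta_n)$
is admissible and $1/p+1/q<1$, then
\[
|\langle\M_{\theta_n}(f)\xi,\eta\rangle|\lesssim
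\|f\|_\infty\|\xi\|_p\|\eta\|_q .
\]
\end{prop}
\begin{proof}
We have
\begin{equation}\label{coupling}
\frac{\langle\pi(\gamma)\xi,\eta\rangle}{\phi(\gamma)}
=\int(\xi\circ\gamma^{-1})\,\overline\eta\,k_{\gamma x}\,d\mu,\qquad
\int(\xi\circ\gamma^{-1})\,k_{\gamma x}\,d\mu=\int\xi\,k_{\gamma^{-1}x}\,d\mu,
\end{equation}
the second identity by unitarity. Apply H\"older's inequality to the measure
$\theta(\gamma)k_{\gamma x}(v)d\mu(v)$ on $\Gamma\times\bX$. Since $\theta$ is
symmetric, we get for conjugate exponents $a,a'$
\begin{equation}\label{holder}
|\langle\M_\theta(f)\xi,\eta\rangle|\le\|f\|_\infty
\Big(\int|\xi|^aF_\theta\,d\mu\Big)^{1/a}
\Big(\int|\eta|^{a'}F_\theta\,d\mu\Big)^{1/a'} .
\end{equation}
The case $a=2$ and the identity $\langle\M_\theta(\one)\one,\one\rangle=1$
give the first assertion.

Let $(\theta_n)$ be admissible, $g\ge0$ and $1<r<\infty$. By Lemma
\ref{max}(1) and \eqref{transfer},
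\[
\int gF_{\theta_n}d\mu\lesssim\int g^*S_{\theta_n}d\mu\lesssim\|g\|_{r'}.
\]
So $F_{\theta_n}$ is bounded in every $L^r$ with $r<\infty$. Choose $a$ with
$a<p$ and $a'<q$, and apply H\"older's inequality to each factor of
\eqref{holder}.
\end{proof}

\section{Analysis of matrix coefficients}\label{coeff}

\subsection{Concentration}
\begin{lemma}\label{Hlarge}
An admissible sequence satisfies
\begin{equation}\label{Hprob}
\theta_n\{\gamma:H(\gamma x)\le L\}\to0\qquad\text{for every }L.
\end{equation}
\end{lemma}
\begin{proof}
Fix $s$. We have $\theta_n\{|\gamma|<s\}\to0$. If $|\gamma|\ge s$ and
$H(\gamma x)\le L$, then $I_s\le CL$ on $\Sh_\gamma$ by \eqref{HI}. By
\eqref{transfer} and the Cauchy-Schwarz inequality, the upper limit in
\eqref{Hprob} is $\lesssim\mu\{I_s\le CL\}^{1/2}$. This tends to $0$ as
$s\to\infty$, by Theorem \ref{HTS} and Lemma \ref{conical}.
\end{proof}

\begin{prop}\label{limit}
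Let $\theta_n$ be weights satisfying \eqref{Hprob}. For $\xi\in C(\cX)$ put
$E_\xi(\gamma)=\int|\xi-\xi(\gamma x)|k_{\gamma x}d\mu$. Then
$\sum_\gamma\theta_n(\gamma)E_\xi(\gamma)\to0$. If also
$\sigma_{\theta_n}\to\mu\otimes\mu$ weak*, then \eqref{conv} holds for
continuous $\xi,\eta$.
\end{prop}
\begin{proof}
Given $\varepsilon>0$, compactness provides $t$ such that $(v|y)>t$ implies
$|\xi(v)-\xi(y)|<\varepsilon$. Then
$E_\xi(\gamma)\le\varepsilon+2\|\xi\|_\infty e^{\alpha t}/H(\gamma x)$, which
proves the first assertion.

For the second, extend $\xi$ and $\eta$ continuously to $\cX$. By
\eqref{coupling},
\[
\Big|\frac{\langle\pi(\gamma)\xi,\eta\rangle}{\phi(\gamma)}
-\xi(\gamma^{-1}x)\overline{\eta(\gamma x)}\Big|
\le\|\xi\|_\infty E_\eta(\gamma)+\|\eta\|_\infty E_\xi(\gamma^{-1}).
\]
So $\langle\M_{\theta_n}(f)\xi,\eta\rangle
=\sigma_{\theta_n}(f\overline\eta\otimes\xi)+o(1)$.
\end{proof}

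\subsection{Changing the weights}
We now construct weights for which $F_\theta$ is bounded pointwise. The
argument is in the spirit of the factorization theorems of Nikishin and
Maurey.

\begin{lemma}\label{measure}
Let $(\theta_n)$ be admissible, let $\tau$ be a finite positive measure on
$\bX$, and let $\kappa>0$. There is $g\in C(\cX)$ with $g\ge0$,
$\int g\,d\mu\le\|\tau\|+\kappa$ and
\[
\limsup_n\theta_n\{\gamma:\tau(k_{\gamma x})>g(\gamma x)+\kappa\}<\kappa .
\]
\end{lemma}
\begin{proof}
Let $0<\varepsilon<\kappa$. By the Lebesgue decomposition and regularity,
$\tau\le g\mu+\tau_1+\tau_2$, where $g\in C(\cX)$ is non-negative,
$\int g\,d\mu\le\|\tau\|+\varepsilon$, the measures $\tau_i$ are finite and
positive, $\|\tau_1\|\le\varepsilon$, and $\tau_2$ is carried by a compact
$\mu$-null set $Q$. We treat the three terms in turn.

By Lemma \ref{Hlarge} and Proposition \ref{limit},
$\int gk_{\gamma x}d\mu-g(\gamma x)$ tends to $0$ in $\theta_n$-probability.

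By Lemma \ref{max}(1), \eqref{transfer} and the weak type inequality,
$\theta_n\{\tau_1(k_{\gamma x})>\kappa/3\}\lesssim(\varepsilon/\kappa)^{1/2}$.

The set $Q_t=\{y\in\cX:(y|v)\ge t\text{ for some }v\in Q\}$ is closed, and
$\mu(Q_t)<\varepsilon$ for large $t$. For such $t$ we have
$\limsup_n\theta_n\{\gamma x\in Q_t\}\le\varepsilon$. If $\gamma x\notin Q_t$,
then $\tau_2(k_{\gamma x})\le\|\tau_2\|e^{\alpha t}/H(\gamma x)$, which tends
to $0$ in probability. It remains to take $\varepsilon$ small.
\end{proof}

\begin{prop}\label{reweight}
Let $\Psi_1,\dots,\Psi_m\in C(\cX\times\cX,\mathbb R)$ and $L,\varepsilon>0$.
There is a weight $\theta$ supported in $\{\gamma:H(\gamma x)>L\}$ such that
$F_\theta<1+\varepsilon$ on $\bX$ and
$|\sigma_\theta(\Psi_i)-\mu\otimes\mu(\Psi_i)|<\varepsilon$ for all $i$.
\end{prop}
\begin{proof}
Let $\mathcal P$ be the set of weights with this support condition. It is
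convex, and non-empty by Lemma \ref{Hlarge}. Suppose the statement fails. Then
the points $(F_\theta,(\sigma_\theta(\Psi_i))_i)$, $\theta\in\mathcal P$, form
a convex subset of $C(\bX,\mathbb R)\times\mathbb R^m$ which is disjoint from
the open convex set
\[
\{(F,s):\max F<1+\varepsilon,\ |s_i-\mu\otimes\mu(\Psi_i)|<\varepsilon
\text{ for all }i\}.
\]
Separate them by a non-zero functional $(\tau,\lambda)$ which is bounded above
on the open set. This forces $\tau\ge0$. With $\Psi=\sum\lambda_i\Psi_i$ we
obtain, for all $\theta\in\mathcal P$,
\begin{equation}\label{separate}
\tau(F_\theta)+\sigma_\theta(\Psi)\ge\|\tau\|+\mu\otimes\mu(\Psi)
+\varepsilon\Big(\|\tau\|+\sum|\lambda_i|\Big).
\end{equation}
Let $\theta_n$ be the ball weights, let $0<\kappa<1/3$, and take $g$ from
Lemma \ref{measure}. The symmetric set
\[
\{\gamma:H(\gamma x)>L,\ \tau(k_{\gamma x})\le g(\gamma x)+\kappa,\
\tau(k_{\gamma^{-1}x})\le g(\gamma^{-1}x)+\kappa\}
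\]
has $\theta_n$-measure at least $1-3\kappa$ for large $n$. Conditioning
$\theta_n$ on this set gives $\theta_n'\in\mathcal P$ with
\[
\limsup_n\big(\tau(F_{\theta_n'})+\sigma_{\theta_n'}(\Psi)\big)\le
\frac{\|\tau\|+2\kappa}{1-3\kappa}+\mu\otimes\mu(\Psi)+6\kappa\|\Psi\|_\infty .
\]
For small $\kappa$ this contradicts \eqref{separate}.
\end{proof}

\section{Conclusion}\label{conclusion}

\begin{proof}[Proof of Theorem A]
(1) Let $(\Psi_i)$ be a dense sequence in $C(\cX\times\cX,\mathbb R)$. Take
$\theta_n$ from Proposition \ref{reweight} with $m=L=n$ and $\varepsilon=1/n$.
Proposition \ref{bounds} gives $\|\M_{\theta_n}\|\to1$. Proposition
\ref{limit} gives \eqref{conv} for continuous $\xi,\eta$, and hence for all
$\xi,\eta\in L^2$.

(2) and (3). Decreasing $p$ and $q$ if necessary, we may assume that they are
finite. The weights are admissible by Proposition \ref{admissible}. By Lemma
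\ref{Hlarge} and Proposition \ref{limit}, \eqref{conv} holds for continuous
$\xi,\eta$. Proposition \ref{bounds} extends it to $L^p\times L^q$.

For the last assertion, note that the annular weights satisfy
\begin{equation}\label{annular}
F_{\theta_n}(v)=\frac1{|C_n|}\sum_{\gamma\in C_n}
\frac{e^{\alpha(v|\gamma x)}}{H(\gamma x)},\qquad
\frac1{|C_n|}\sum_{\gamma\in C_n}e^{\alpha(v|\gamma x)}\lesssim I_n(v).
\end{equation}
The inequality follows from \eqref{compare}, \eqref{transfer} and
$\|S_{\theta_n}\|_\infty\lesssim1$. If $\mu$ is Ahlfors $\alpha$-regular, then
$I_n\asymp n$ on $\Lambda$ by \eqref{layer}, and $H(\gamma x)\asymp n$ on
$C_n$ by \eqref{HI}. So $\|F_{\theta_n}\|_\infty\lesssim1$, and \eqref{conv}
extends to $L^2\times L^2$.
\end{proof}

\begin{proof}[Proof of Corollary B]
The first assertion is Theorem A(1) with $f=\one$. A bounded operator $T$
commuting with $\pi(\Gamma)$ commutes with the weak limits $\M(f)$. Hence
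$Tf=T\M(f)\one=\M(f)T\one=\langle T\one,\one\rangle f$ for all continuous $f$,
and $T$ is scalar.
\end{proof}

\section{Geometrically finite groups}\label{cusps}

\subsection{Cusps and the global measure formula}
Let $\Gamma$ and $\theta_n$ be as in Theorem C, with $X=\mathbb H^{\nu+1}$.
The group is divergent, its BMS measure is finite, and every cusp has rank
$k<2\alpha$ \cite{Su}. Its spectrum is non-arithmetic \cite{Ki}. So Theorem
A(3) applies.

We recall the structure of the cusps \cite{Bow}. Let $Y$ be a closed uniform
neighbourhood of the convex hull of $\Lambda$ which contains $x$. There is an
invariant, locally finite family of open horoballs centred at the parabolic
points, with disjoint closures and missing $\Gamma x$, whose complement $Y_0$
in $Y$ is cocompact. The family consists of finitely many orbits.

Given one of these horoballs, use the upper half-space
$\{(z,s):z\in\mathbb R^\nu,\ s>0\}$ in which it is $\{s>1\}$. Recall that
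\begin{equation}\label{cosh}
\cosh d\big((z,s),(z',s')\big)=\frac{|z-z'|^2+s^2+s'^2}{2ss'} .
\end{equation}
The stabilizer $P$ of the horoball acts on $\mathbb R^\nu$ by Euclidean
isometries. A subgroup $P_0\cong\mathbb Z^k$ of finite index acts as a lattice
of translations on a $k$-plane, which we may assume contains $0$. Here $k$ is
the rank of the cusp. The horizontal projection of $\Gamma x$ stays within
bounded distance of this plane.

Let $y=(z,s)$ with $s\gtrsim1$. If an orbit point of height $\asymp1$ is
within distance $\ell$ of $y$, then by \eqref{cosh} $s\lesssim e^\ell$, and
their horizontal distance is $\lesssim(se^\ell)^{1/2}$. Hence
\begin{equation}\label{count}
\#\{\gamma:\gamma x\text{ has height}\asymp1,\ d(y,\gamma x)\le\ell\}\lesssim
\begin{cases}e^{k\ell}&\text{in all cases},\\
e^{k\ell/2}&\text{if }s\asymp1.\end{cases}
\end{equation}

Define a function $m$ on $Y$ by $m=1$ on $Y_0$, and
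$m(y)=e^{(k-\alpha)d(y,\Gamma x)}$ in a horoball of rank $k$. It is
$\Gamma$-invariant, and changes by a bounded factor over bounded distances.
Let $w_t$ be the point of the ray $[x,w)$ with $|w_t|=t$. The global measure
formula \cite[Theorem 2]{SV} states that
$\mu(B(w,e^{-t}))\asymp e^{-\alpha t}m(w_t)$ for $w\in\Lambda$ and $t\ge0$.
With \eqref{layer} and \eqref{HI} it gives
\begin{equation}\label{GMF}
I_s(w)\asymp1+\int_0^sm(w_t)\,dt,\qquad
H(\gamma x)\asymp1+\int_{[x,\gamma x]}m .
\end{equation}

\subsection{Cusps of small rank}
\begin{proof}[Proof of Theorem C(1)]
Here $m\le1$. By Proposition \ref{bounds} and Theorem A(3), it suffices to
bound $F_{\theta_n}(v)$ uniformly in $n$ and $v\in\Lambda$.

For $\gamma\in C_n$ put $t=\lfloor(v|\gamma x)\rfloor$, $\ell=n-t$ and
$y=v_t$. The path $[x,y]\cup[y,\gamma x]$ fellow-travels $[x,\gamma x]$, and
$d(y,\gamma x)=\ell+O(1)$. Fix a small $\varepsilon>0$, and call $\gamma$
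\emph{bad} if $\int_{[y,\gamma x]}m<\varepsilon\ell$. If $\gamma$ is not bad,
then \eqref{GMF} gives
\[
H(\gamma x)\gtrsim I_t(v)+\varepsilon\max\{\ell,0\}\gtrsim\varepsilon I_n(v).
\]
By \eqref{annular}, these elements contribute $O(1/\varepsilon)$ to
$F_{\theta_n}(v)$. A bad element has $\ell\ge1$ and contributes
$O(e^{-\alpha\ell})$. So it suffices to find $\alpha'<\alpha$ such that there
are $O(e^{\alpha'\ell})$ bad elements with a given $\ell$. Note that $\ell$
determines $y$.

Parametrize $[y,\gamma x]$ by arc length from $y$. Mark the integer times
$s_1<\dots<s_j$ at which it is within distance $1$ of $Y_0$. The last integer
time is marked. If $\gamma$ is bad, then $j\lesssim1+\varepsilon\ell$. Choose
$\gamma_i$ with $\gamma_ix$ at bounded distance from the point at time $s_i$.
For a given set of marked times we count the possibilities.

If $s_{i+1}>s_i+1$, the segment between these times lies in one horoball.
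Given $\gamma_i$, there are boundedly many choices for that horoball. By
\eqref{count} there are $O(e^{\alpha(s_{i+1}-s_i)/2})$ choices for
$\gamma_{i+1}$. This bound also holds if $s_{i+1}=s_i+1$. Given $\gamma_j$,
there are $O(1)$ choices for $\gamma$.

If $s_1=0$, there are $O(1)$ choices for $\gamma_1$. Otherwise the initial
segment lies in the horoball containing $y$, of rank $k$ say, and there are
$O(e^{ks_1})$ choices. If $k=\alpha$, then $m=1$ on that segment, so
$s_1\le\varepsilon\ell$.

Put $\alpha_0=\max\{\alpha/2,\lceil\alpha\rceil-1\}<\alpha$. We have shown
that each set of marked times accounts for at most
$C^je^{(\alpha_0+\alpha\varepsilon)\ell}$ bad elements. The number of such
sets is
$\sum_{j\le C(1+\varepsilon\ell)}\binom{\ell+O(1)}{j}
=O(e^{c(\varepsilon)\ell})$,
where $c(\varepsilon)\to0$ as $\varepsilon\to0$. A small $\varepsilon$ gives
the required $\alpha'$.
\end{proof}

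\subsection{Cusps of large rank}
\begin{proof}[Proof of Theorem C(2)]
Use the half-space of a cusp of maximal rank $k>\alpha$, and put $r(u)=|u(0)|$
for $u\in P$. Choose a set $A$ of representatives of $\Gamma/P$ such that the
points $a^{-1}x=(z_a,s_a)$, $a\in A$, have $z_a$ bounded. By \eqref{cosh},
\[
s_a\asymp e^{-|a|},\qquad e^{|au|}\asymp e^{|a|}(1+r(u))^2\quad(u\in P).
\]
Let $A_n=\{a\in A:|a|\le n/4\}$ and $W_n=\sum_{a\in A_n}e^{-\alpha|a|}$. Since
$2\alpha>k$, the series $\sum_{u\in P}(1+r(u))^{-2\alpha}$ converges. Together
with Theorem \ref{roblin} this gives $W_n\gtrsim Z_{n/4-O(1)}\gtrsim n$.

Let $a,b\in A_n$ and $\ell=n-|a|-|b|\ge n/2$. Put
$P_{a,b}=\{u\in P_0:aub^{-1}\in C_n\}$. We have
$|aub^{-1}|=d(a^{-1}x,ub^{-1}x)$. So by \eqref{cosh}, $u\in P_{a,b}$ means
that $|z_a-uz_b|\in[r_-,r_+)$, where, uniformly in $a$ and $b$,
\[
r_\pm\sim(s_as_be^{n\pm\rho})^{1/2}\asymp e^{\ell/2}.
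\]
Since $|z_a-uz_b|=r(u)+O(1)$, counting lattice points gives
$|P_{a,b}|\asymp e^{k\ell/2}$ for large $n$.

For $u\in P_{a,b}$, the geodesic $[a^{-1}x,ub^{-1}x]$ passes within bounded
distance of $x$ and of $ux$. It therefore splits into three arcs with
endpoints near $\Gamma x$, whose lengths are $|a|$, $\ell$ and $|b|$ up to
$O(1)$. As $m\le e^{(k-\alpha)d(\cdot,\Gamma x)}$, \eqref{GMF} gives
$H(aub^{-1}x)\lesssim e^{(k-\alpha)\ell/2}$. Consequently
\begin{equation}\label{cuspsum}
\frac1{|C_n|}\sum_{u\in P_{a,b}}\frac1{\phi(aub^{-1})}\gtrsim
e^{-\alpha n}e^{k\ell/2}e^{\alpha n/2}e^{-(k-\alpha)\ell/2}
=e^{-\alpha(|a|+|b|)/2}.
\end{equation}

Fix $n$. Let $\zeta_0\ge0$ be a unit vector of $L^2$ supported in a small
Euclidean ball whose $P_0$-translates are disjoint. Put
$\zeta=|\Phi|^{-1/2}\sum_{u\in\Phi}\pi(u)\zeta_0$, where $\Phi$ is a cube in
$P_0\cong\mathbb Z^k$. If $\Phi$ is large, then
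$\langle\pi(u)\zeta,\zeta\rangle\ge1/2$ for all $u$ in the finite set
$\bigcup_{a,b}P_{a,b}$. Translating $\Phi$ far away, we can also make the
support of $\zeta$ as close to $\infty$ as we wish. The points $a\infty$,
$a\in A_n$, are distinct, so the vectors $\pi(a)\zeta$ then have disjoint
supports.

Put $\xi=\sum_{a\in A_n}e^{-\alpha|a|/2}\pi(a)\zeta$, so that
$\|\xi\|_2^2=W_n$. We have
\[
\langle\M_{\theta_n}(\one)\xi,\xi\rangle
=\sum_{a,b\in A_n}\frac{e^{-\alpha(|a|+|b|)/2}}{|C_n|}\sum_{\gamma\in C_n}
\frac{\langle\pi(a^{-1}\gamma b)\zeta,\zeta\rangle}{\phi(\gamma)} .
\]
All terms are non-negative. Keeping those with $a^{-1}\gamma b\in P_{a,b}$ and
using \eqref{cuspsum}, we see that the sum is $\gtrsim W_n^2$. Hence
$\|\M_{\theta_n}(\one)\|\gtrsim W_n\gtrsim n$. The last assertion follows from
the Banach-Steinhaus theorem.
\end{proof}

\section{Conformal densities with convergent Poincar\'e series}
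\label{dichotomy}

\subsection{Square-integrable coefficients}
In this section $\Gamma$ acts ergodically on $(\bX,\mu)$. We call $\pi$
\emph{square-integrable} if it is contained in a multiple of the regular
representation. For $K\subset\bX$, let $L^\infty(K)$ denote the bounded
functions vanishing outside $K$.

\begin{lemma}\label{L2}
Let $\mu(K)>0$ and $0\ne h_0\in L^2$. Suppose that
$\gamma\mapsto\langle\psi h_0,\pi(\gamma)\xi\rangle$ belongs to
$\ell^2(\Gamma)$ for every Lipschitz function $\psi$ on $\bX$ and every
$\xi\in L^\infty(K)$. Then $\pi$ is square-integrable.
\end{lemma}
\begin{proof}
We use the classical polar decomposition argument. Let $\mathcal H$ be the
largest closed invariant subspace on which $\pi$ is square-integrable. The
operator $\xi\mapsto(\langle\xi,\pi(\gamma)(\psi h_0)\rangle)_\gamma$ from
$L^2$ to $\ell^2(\Gamma)$, on its maximal domain, is closed and equivariant.
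Its domain contains the span of $\pi(\Gamma)L^\infty(K)$, which is dense by
ergodicity. The partial isometry in its polar decomposition embeds the closed
span of $\pi(\Gamma)(\psi h_0)$ equivariantly in $\ell^2(\Gamma)$. So
$\psi h_0\in\mathcal H$.

The vectors $\psi h_0$ are dense in $L^2(\{h_0\ne0\})$. Ergodicity now gives
$\mathcal H=L^2$.
\end{proof}

\subsection{The dichotomy}
\begin{proof}[Proof of Theorem D]
The regular representation of an infinite discrete group has no irreducible
subrepresentation, so the two alternatives exclude each other. By Corollary B
we may assume that $\sum e^{-\alpha|\gamma|}<\infty$.

Suppose first that $I_\infty<\infty$ on a set of positive measure. Then
$I_\infty$ is bounded on some compact set $K$ of positive measure. Given
$\gamma$, choose $w\in K$ maximizing $(w|\gamma x)$. By \eqref{hyp},
$(v|\gamma x)\le(v|w)+\delta$ for $v\in K$. Hence
$\int_Kb_{\gamma x}d\mu\le e^{\alpha\delta}e^{-\alpha|\gamma|/2}I_\infty(w)$.
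This is square-summable in $\gamma$, so Lemma \ref{L2} applies with
$h_0=\one_K$.

From now on $I_\infty=\infty$ almost everywhere and $\pi$ is reducible. We
show in three steps that $\pi$ is square-integrable.

\medskip
\textbf{Step 1: a Bessel inequality on a cone.}
Let $T$ be a non-scalar bounded operator commuting with $\pi(\Gamma)$. By
ergodicity $T$ is not a multiplication operator, so it does not commute with
the maximal abelian algebra $L^\infty$. By regularity of $\mu$, there are
disjoint compact sets $U,V\subset\bX$ with $\one_VT\one_U\ne0$. Put
\[
t=\delta+\max_{u\in U,\,v\in V}(u|v),\qquad R_1=3\delta+1,\qquad
R_2=R_1+2t+2\delta,
\]
\[
\Gamma_V=\{\gamma:(\gamma x|v)>t\text{ for some }v\in V\},\qquad
N(v)=\#\{\gamma:v\in\Sh_{R_2}(\gamma x)\}.
\]
By \eqref{upper}, $N$ is integrable, hence finite almost everywhere. So there
are $N_0$ and $g\in L^2$, vanishing outside $U'=U\cap\{N\le N_0\}$, such that
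$h:=Tg$ satisfies $\one_Vh\neq0$.

We claim that the sets $\gamma^{-1}U'$, $\gamma\in\Gamma_V$, have multiplicity
at most $N_0$. For $\gamma\in\Gamma_V$ and $u\in U$, \eqref{hyp} gives
$(u|\gamma x)\le t$. So $\gamma^{-1}U\subset\Sh_t(\gamma^{-1}x)$ by
\eqref{ident}. Fix $v$. Among the $\gamma\in\Gamma_V$ with $\gamma v\in U'$,
let $\gamma_0$ be a shortest one. For any such $\gamma$, \eqref{aligned} gives
\[
\beta_v(\gamma_0^{-1}x,\gamma^{-1}x)\ge|\gamma|-2t-|\gamma_0|
\ge|\gamma_0\gamma^{-1}|-4t-2\delta .
\]
Thus $\gamma_0v\in\Sh_{2t+\delta}(\gamma_0\gamma^{-1}x)$. Since
$N(\gamma_0v)\le N_0$, the claim follows.

The vector $\pi(\gamma^{-1})g$ vanishes outside $\gamma^{-1}U'$. By the
Cauchy-Schwarz inequality we deduce, for every $\xi\in L^2$,
\begin{equation}\label{bessel}
\sum_{\gamma\in\Gamma_V}|\langle h,\pi(\gamma)\xi\rangle|^2
=\sum_{\gamma\in\Gamma_V}|\langle\pi(\gamma^{-1})g,T^*\xi\rangle|^2
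\le N_0\|g\|_2^2\|T\|^2\|\xi\|_2^2 .
\end{equation}

\medskip
\textbf{Step 2: a uniform bound for a restricted Poincar\'e series.}
By Lemma \ref{max}(2) and Egorov's theorem, there is a set $K\subset V$ of
positive measure on which $N$ is bounded, $|h|$ is bounded away from zero, and
$J_sh\to0$ uniformly. Let
$X_K=\{y\in X:\Sh_{R_1}(y)\cap K\ne\varnothing\}$. For
$w\in\Sh_{R_1}(y)\cap K$, \eqref{HI} gives
$|\int hk_y\,d\mu-h(w)|\lesssim J_{|y|}h(w)$. So there is $s_0>R_1+t+\delta$
such that
\begin{equation}\label{fatou}
|\langle h,b_y\rangle|\gtrsim e^{-\alpha|y|/2}H(y)\ge
e^{-\alpha|y|/2}\|\mu_y\|\qquad(y\in X_K,\ |y|\ge s_0).
\end{equation}
We claim that
\begin{equation}\label{green}
\sup_{y\in X}\ \sum_{\gamma:\,\gamma y\in X_K}
e^{-\alpha|\gamma y|}\|\mu_y\|<\infty .
\end{equation}
The sum depends only on the orbit of $y$, so we may assume that $y\in X_K$.
Fix $w\in\Sh_{R_1}(y)\cap K$.

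Apply \eqref{bessel} to $\xi=b_y$, and \eqref{fatou} to the points $\gamma y$.
Since $\|b_y\|_2^2=\|\mu_y\|=\|\mu_{\gamma y}\|$, the terms of \eqref{green}
with $\gamma\in\Gamma_V$ and $|\gamma y|\ge s_0$ have sum $O(1)$. Every term
is at most $1$, because $\|\mu_{\gamma y}\|\le e^{\alpha|\gamma y|}$. It is
therefore enough to bound the number of remaining terms.

At most $\#\{\gamma:|\gamma|\le2s_0\}$ of them have $|\gamma y|<s_0$. Suppose
that $|\gamma y|\ge s_0$ and $\gamma\notin\Gamma_V$, and pick
$w'\in\Sh_{R_1}(\gamma y)\cap K$. Then $(\gamma x|w')\le t$ and
$(\gamma y|w')>t+\delta$, so $(\gamma x|\gamma y)\le t+\delta$ by \eqref{hyp}.
By \eqref{ident},
\[
|y|\ge(y|\gamma^{-1}x)\ge|\gamma|-t-\delta .
\]
Another use of \eqref{hyp} gives $w\in\Sh_{R_1+t+2\delta}(\gamma^{-1}x)$. So
there are at most $N(w)\le\sup_KN$ such elements. This proves \eqref{green}.

\medskip
\textbf{Step 3: localization.}
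Let $V'=\{v'\in\bX:(v'|v)>t+\delta\text{ for some }v\in V\}$, an open
neighbourhood of $V$. Let $\psi$ be a Lipschitz function vanishing outside
$V'$, and let $\xi\in L^\infty(K)$. Choose $w_\gamma\in\Sh_\gamma$ and write
\[
\langle\psi h,\pi(\gamma)\xi\rangle
=\psi(w_\gamma)\langle h,\pi(\gamma)\xi\rangle+E(\gamma).
\]
If $|\gamma|$ is large and $\psi(w_\gamma)\ne0$, then $\gamma\in\Gamma_V$ by
\eqref{hyp}. So the first term is in $\ell^2(\Gamma)$ by \eqref{bessel}.

By \eqref{compare}, $|\psi(v)-\psi(w_\gamma)|\lesssim e^{-(v|\gamma x)}$.
Hence $|E(\gamma)|\lesssim\sum_{j\ge0}e^{-j}E_j(\gamma)$, where
\[
E_j(\gamma)=\int_{A_{\gamma,j}}|h|\,b_{\gamma x}\,d\mu,\qquad
A_{\gamma,j}=\{v\in\gamma K:j\le(v|\gamma x)<j+1\}.
\]
Since $\int_Ab_{\gamma x}^2d\mu=\mu(\gamma^{-1}A)$, the Cauchy-Schwarz
inequality gives
\begin{equation}\label{Ej}
\sum_\gamma E_j(\gamma)^2\le\int|h(v)|^2
\sum_{\gamma:\,v\in A_{\gamma,j}}\mu(\gamma^{-1}A_{\gamma,j})\,d\mu(v).
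\end{equation}
Fix $v$ and $j$, and let $y$ be the point of $[x,v)$ with $|y|=j$. Suppose
that $v\in A_{\gamma,j}$, and let $v'\in A_{\gamma,j}$. By \eqref{hyp},
$(y|\gamma x)\ge j-\delta$ and $(v'|y)\ge j-2\delta$. So
$d(\gamma x,y)\le|\gamma|-j+2\delta$, and
\[
\beta_{v'}(\gamma x,y)=2(v'|y)-j-2(v'|\gamma x)+|\gamma|
\ge|\gamma|-j-4\delta-2\ge d(\gamma x,y)-2R_1 .
\]
Therefore $\gamma^{-1}A_{\gamma,j}\subset\Sh_{R_1}(\gamma^{-1}y)\cap K$. In
particular $\gamma^{-1}y\in X_K$, and by \eqref{upper}
\[
\mu(\gamma^{-1}A_{\gamma,j})\lesssim e^{-\alpha|\gamma^{-1}y|}\|\mu_y\|.
\]
By \eqref{green}, the inner sum in \eqref{Ej} is bounded uniformly in $v$ and
$j$. Thus $\|E_j\|_{\ell^2}\lesssim\|h\|_2$, and $E\in\ell^2(\Gamma)$.

Finally choose a Lipschitz function $\psi_0$ equal to $1$ on $V$ and to $0$
outside $V'$. Lemma \ref{L2} applies with $h_0=\psi_0h$.
\end{proof}

\subsection{Commutator subgroups of free groups}
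\begin{proof}[Proof of Corollary E]
Let $\Gamma=[\mathbb F_k,\mathbb F_k]$, let $x$ be the identity vertex, and
put $q=2k-1$. The uniform measure defines a conformal density of dimension
$\log q$, and $\phi(\gamma)\asymp(1+|\gamma|)q^{-|\gamma|/2}$ by \eqref{HI}.
The Poisson transform of a bounded $\Gamma$-invariant function descends to a
bounded harmonic function on $\mathbb Z^k$, which is constant. So $\Gamma$
acts ergodically.

Let $[\gamma]\in\mathbb Z^k$ be the image of $\gamma\in\mathbb F_k$. For
$u<1/q$ close to $1/q$ and $m=0,1,2$, put
\[
G_m(z)=\sum_{[\gamma]=z}(1+|\gamma|)^mu^{|\gamma|}\qquad(z\in\mathbb Z^k).
\]
These functions are even. The sums $\chi_n$ of the words of length $n$ satisfy
$\chi_1^2=\chi_2+q+1$, and $\chi_1\chi_n=\chi_{n+1}+q\chi_{n-1}$ for $n\ge2$.
So the Fourier transforms, for $\omega\in[-\pi,\pi]^k$, are
\[
\widehat G_0=\frac{1-u^2}{\Delta},\qquad
\widehat G_{m+1}=\partial_u(u\widehat G_m),\qquad
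\Delta=1-2u\sum_i\cos\omega_i+qu^2\asymp(1-qu)+|\omega|^2 .
\]
In particular $G_0(0)$ is unbounded as $u\to1/q$ only for $k=2$. Put
$J=\int\Delta^{-3}d\omega$. Since $|\widehat G_m|\lesssim\Delta^{-m-1}$,
Fourier inversion and Parseval's identity give
\begin{equation}\label{triangle}
\sup_zG_2(z)\lesssim J,\qquad\sum_zG_1(z)G_0(z)\lesssim J .
\end{equation}

If $k\ge7$, then $J$ stays bounded as $u\to1/q$. So
$\sum_{\gamma\in\Gamma}\phi(\gamma)^2<\infty$, and $\pi$ is square-integrable
by Lemma \ref{L2}. In particular it is reducible.

Let $k\le6$, so that $J\to\infty$. We have
$\widehat G_2=2u^2(1-u^2)(\partial_u\Delta)^2\Delta^{-3}+O(\Delta^{-2})$, and
$\partial_u\Delta=2-2k\ne0$ at $(u,\omega)=(1/q,0)$. Since
$\int\Delta^{-2}d\omega\lesssim J^{2/3}$, we get $G_2(0)\asymp J$. Put
\[
c_u(\gamma)=J^{-1}\phi(\gamma)(qu)^{|\gamma|}\quad(\gamma\in\Gamma),\qquad
\zeta_u=\sum_{\gamma\in\Gamma}c_u(\gamma)\pi(\gamma)\one .
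\]
Then $\int\zeta_u\,d\mu\asymp1$ and $\|c_u\|_{\ell^2}^2\lesssim1/J\to0$.

We now bound
$\|\zeta_u\|_2^2=\sum c_u(\gamma)c_u(\gamma')\phi(\gamma^{-1}\gamma')$. Write
$\gamma=ab$ and $\gamma'=ab'$, where $a$ is the longest common prefix, and let
$i,j,l$ be the lengths of $a,b,b'$. Then $[b]=[b']=-[a]$, and the summand is
\[
\lesssim J^{-2}(1+i+j)(1+i+l)(1+j+l)\,u^{i+j+l}.
\]
Up to a constant, the polynomial factor is at most the sum of $(1+i)^2(1+j)$
over the permutations of $(i,j,l)$. By \eqref{triangle},
\[
\|\zeta_u\|_2^2\lesssim J^{-2}\sum_zG_2(z)G_1(z)G_0(z)\lesssim1 .
\]

Suppose that $\pi$ is contained in $\bigoplus\ell^2(\Gamma)$. Projecting
finitely supported vectors onto $L^2$ gives a dense set of $\eta$ for which
$\gamma\mapsto\langle\pi(\gamma)\one,\eta\rangle$ is in $\ell^2(\Gamma)$. For
these, $\langle\zeta_u,\eta\rangle=O(\|c_u\|_{\ell^2})\to0$. So $\zeta_u\to0$
weakly, which contradicts $\int\zeta_u\,d\mu\asymp1$. By Theorem D, $\pi$ is
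irreducible.
\end{proof}

\end{document}
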